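\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\title{Large bipartite subgraphs of $K_r$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every fixed $r$, every $K_r$-free graph with $e$ edges has a bipartite subgraph with at least $e/2+e^{5/8-o(1)}$ edges. This follows from a spectral theorem: a graph with average degree $d$ and smallest eigenvalue $-\lambda$, where $\lambda=o(d^{1/4}/\sqrt{\log d})$, contains an almost complete subgraph on $\Omega(d/\lambda)$ vertices. The exponent $1/4$ is best possible. The same theorem gives the bound $n^{1/4-o(1)}$ in Chowla's cosine problem.
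\end{abstract}

\section{Introduction}

For a graph $G$ with $e$ edges, let $b(G)$ be the largest number of edges in a bipartite subgraph of $G$. A random partition shows that $b(G)\ge e/2$, and the difference $b(G)-e/2$ is called the \emph{surplus} of $G$. Edwards \cite{Ed} proved that the surplus is always $\Omega(\sqrt e)$, which is tight for complete graphs. A basic question in the extremal theory of Max Cut, going back to Erd\H{o}s and Lov\'asz, is how much more can be guaranteed when $G$ contains no copy of a fixed graph $H$.

For very dense graphs there are exact results. Sudakov \cite{Su} proved that a $K_4$-free graph on $n$ vertices satisfies $b(G)\ge e-n^2/9$, and a balanced version of this was recently obtained in \cite{BBGK}. The general problem, recalled at the beginning of \cite{Su}, is to bound the surplus in terms of $e$ alone. Alon \cite{A} showed that for triangle-free graphs the answer has order $e^{4/5}$. Alon, Bollob\'as, Krivelevich and Sudakov \cite{ABKS} conjectured a lower bound with exponent larger than $3/4$ for every $H$. Since an $H$-free graph is $K_r$-free for $r=|V(H)|$, cliques are the main case. Glock, Janzer and Sudakov \cite{GJS} proved that $K_r$-free graphs have surplus $\Omega_r(e^{1/2+3/(4r-2)})$. This exponent tends to $1/2$ as $r$ grows, and only in 2025 did Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} show that the exponent $1/2+\delta$ works for all $r$, where $\delta$ is a small absolute constant. Here we obtain the exponent $5/8$, which improves the bounds known to us for every $r\ge7$.

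\begin{theo}\label{cut}
There is an absolute constant $c>0$ such that every $K_r$-free graph $G$ with $e\ge2$ edges satisfies
$$b(G)\ge \frac e2+\frac{c\,e^{5/8}}{\sqrt r\,\log^3 e}.$$
\end{theo}

We deduce this from our main result, which concerns the smallest eigenvalue of the adjacency matrix. The \emph{density} of a set $S$ of vertices is $2e(S)/|S|^2$.

\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let $G$ be a graph with average degree $d\ge2$ whose eigenvalues are all at least $-\lambda$, where $\lambda\ge1$. Then $G$ has a set of at least $d/(C\lambda)$ vertices with density at least
$$1-\frac{C\lambda^2\log d}{\sqrt d}.$$
\end{theo}

Thus $G$ contains an almost complete subgraph as soon as $\lambda=o(d^{1/4}/\sqrt{\log d})$, however many vertices it has. The size $d/\lambda$ has the right order, as Hamming graphs show. In Section 3 we check that the conclusion can fail when $\lambda$ has order $d^{1/4}$, so the threshold is sharp up to the factor $\sqrt{\log d}$.

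The closest earlier results are again in \cite{JMTZ}. It is proved there that $\lambda\le d^\gamma$, with $\gamma<1/10$, forces a clique of size $d^{1-O(\gamma)}$. That paper also reaches the exponent $1/4$ for dense graphs: if $\lambda\le n^{1/4-\delta}$, then $G$ differs from a disjoint union of cliques in $o(n^2)$ edges.

Bounds of this kind are connected with a classical problem in harmonic analysis. Chowla \cite{Ch} conjectured that for every set $\Gamma$ of $n$ positive integers, the sum $\sum_{a\in\Gamma}\cos ax$ takes a value below $-c\sqrt n$. Ruzsa \cite{Ru} proved the bound $-\exp(c\sqrt{\log n})$, and the first polynomial bounds were found independently in \cite{JMTZ} and by Bedert \cite{Be}. The best one known to us is Bedert's $-n^{1/5-o(1)}$. Theorem \ref{main} improves it.

\begin{coro}\label{chowla}
There is an absolute constant $c>0$ such that every set $\Gamma$ of $n\ge2$ positive integers satisfies
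$$\min_x\sum_{a\in\Gamma}\cos ax\le-\frac{c\,n^{1/4}}{\sqrt{\log n}}.$$
\end{coro}

Let $A$ be the adjacency matrix of $G$. As in \cite{JMTZ}, our starting point is that the positive semidefinite matrix $A+\lambda I$ differs from its entrywise square only on the diagonal. We use this to build an isometry which splits one vertex into two. When $d$ is much larger than $\lambda^4$, repeated splitting produces a long list of random vertices, any two of which are likely to be adjacent. The tensor squares we use are those behind the absolute bound of Delsarte, Goethals and Seidel \cite{DGS}. Two further ideas are adapted from quantum information theory. One is that a state which can be broadcast must be classical \cite{BCFJS}. The other is the use of complex interpolation to study near equality in contraction inequalities, as in \cite{JRSWW}. No results from that area are needed.

In the next section we first prove Theorem \ref{main}, and then derive Theorem \ref{cut} and Corollary \ref{chowla} from it. Section 3 contains the example showing sharpness and some open questions.

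\medskip
\noindent
{\bf Notation.}\, We write $E$ for the edge set of $G$ and $e(S)$ for the number of edges inside $S$. A vertex is not adjacent to itself, so $uw\notin E$ includes the case $u=w$. The entrywise product of matrices is $X\circ Y$, and $X\preceq Y$ means that $Y-X$ is positive semidefinite. For vectors, matrices and tensors alike, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the entrywise inner product and the Euclidean norm. The operator norm is $\|\cdot\|_{\op}$, and the trace norm (the sum of the singular values) is $\|\cdot\|_1$. The standard basis vectors are $1_x$. Logarithms are natural.

\section{Proofs}
\subsection{Main result}

Until the proof of Theorem \ref{main} itself, $G$ is a graph with $n$ vertices, average degree $d$ and adjacency matrix $A$. We put
$$B=A+\lambda I,\qquad M=B\circ B=B+(\lambda^2-\lambda)I,\qquad \eps=\lambda^4/d,$$
and we assume that
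\begin{equation}\label{assume}
\lambda\ge2,\qquad \eps\le10^{-4},\qquad \text{all eigenvalues of $B$ and $M$ lie in $[1,d^2]$.}
\end{equation}
Note that $B$ and $M$ commute.

Let $R=B^{1/2}$ and let $z_x$ be the column of $R$ indexed by the vertex $x$, so that $\langle z_x,z_y\rangle=B_{xy}$. The vectors $z_x\otimes z_x$ and the basis $M^{1/2}1_x$ have the same Gram matrix $M$. Hence the rule
$$V\big(M^{1/2}1_x\big)=z_x\otimes z_x$$
defines a linear isometry $V:\mathbb R^n\to\mathbb R^n\otimes\mathbb R^n$, whose range consists of symmetric tensors.

To write $V$ in coordinates, let $D_a$ be the diagonal matrix with diagonal $z_a$, and put $V_a=RD_aM^{-1/2}$. Then $(Vf)(u,a)=(V_af)(u)$, and
\begin{equation}\label{kraus}
\sum_aV_a^TV_a=I,\qquad \sum_aD_aXD_a=B\circ X\quad\text{for every matrix }X.
\end{equation}

Put $N=\tr(BM)=\sum_{x,y}B_{xy}^3=n(d+\lambda^3)\ge nd$. Our main object is the symmetric unit tensor
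$$\psi=N^{-1/2}\sum_xz_x\otimes z_x\otimes z_x.$$
Let $P=(BM)^{1/2}=RM^{1/2}$. Then $\psi(u,w,a)$ is the $(u,w)$ entry of the matrix
$$Y_a=N^{-1/2}RD_aR=N^{-1/2}V_aP.$$
Since $Y_a$ is symmetric, we have
\begin{equation}\label{sym}
V_aP=PV_a^T,\qquad \sum_aY_a^2=\sum_aY_a^TY_a=BM/N.
\end{equation}

Applying $V$ to the first coordinate of $\psi$ gives a unit tensor $\varphi=(V\otimes I\otimes I)\psi$ with four coordinates. Its entries are $\varphi(u,a,w,b)=(V_aY_b)_{uw}$. The first lemma says that $\varphi$ is almost symmetric, and it explains the exponent $1/4$.

\begin{lemma}\label{four}
If $\varphi'$ is obtained from $\varphi$ by permuting the four coordinates, then $\|\varphi-\varphi'\|\le2\sqrt\eps$.
\end{lemma}

\noindent
{\bf Proof.}\, Let $F=M^{1/2}-B^{1/2}$. The symmetric tensor $\varphi_0=N^{-1/2}\sum_xz_x^{\otimes4}$ satisfies
$$\varphi_0-\varphi=N^{-1/2}(V\otimes I\otimes I)\sum_xF1_x\otimes z_x\otimes z_x.$$
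As $V$ is an isometry,
$$\|\varphi_0-\varphi\|^2=\frac1N\sum_{x,y}(F^2)_{xy}B_{xy}^2=\frac{\tr(F^2M)}N.$$
If $\beta$ and $\beta'=\beta+\lambda^2-\lambda$ are corresponding eigenvalues of $B$ and $M$, then
$$(\sqrt{\beta'}-\sqrt\beta)^2\beta'\le(\beta'-\beta)^2\le\lambda^4.$$
Therefore $\|\varphi_0-\varphi\|^2\le n\lambda^4/N\le\eps$. Since $\varphi'$ is at the same distance from $\varphi_0$, the lemma follows.
\hfill$\Box$

\medskip
Next we need a general fact about linear operators. It allows us to deal with eigenvalues of $B$ of very different sizes at the cost of one logarithm.

\begin{lemma}\label{harnack}
Let $L\ge1$ and $0<\eps\le1/4$. Let $\cS$ and $\cT$ be operators on a finite-dimensional Euclidean space, where $\cS$ is symmetric with eigenvalues in $[\exp(-L),\exp(L)]$. Suppose that $\|\cT\|_{\op}\le1$ and $\|\cS^{-1}\cT\cS\|_{\op}\le1$. If a unit vector $y$ satisfies $\langle y,\cT y\rangle\ge1-2\eps$, then
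$$\langle y,\cS^{-1/2}\cT\cS^{1/2}y\rangle\ge1-16L\sqrt\eps.$$
\end{lemma}

\noindent
{\bf Proof.}\, The function $f(\zeta)=y^T\cS^{-\zeta}\cT\cS^{\zeta}y$ is entire, and it is bounded on the strip $0\le\operatorname{Re}\zeta\le1$. Purely imaginary powers of $\cS$ are unitary, so $|f|\le1$ on the two boundary lines. By the three lines theorem, $|f|\le1$ on the whole strip. Hence $h=1-\operatorname{Re}f$ is a nonnegative harmonic function there.

Put $t=\log(1+\sqrt\eps)/L$, so that $\sqrt\eps/(2L)\le t\le1/2$. The vectors $g=\cS^{-t}y-y$ and $g'=\cS^ty-y$ have norm at most $\sqrt\eps$. We also have $\|y-\cT y\|^2\le2-2\langle y,\cT y\rangle\le4\eps$, and the same bound holds for $\cT^T$. Since $\langle y+g,y+g'\rangle=1$, expanding gives
$$h(t)=\langle y+g,(I-\cT)(y+g')\rangle\le2\eps+2\eps+2\eps+2\eps=8\eps.$$
Harnack's inequality in the disc with center $1/2$ and radius $1/2$ gives $h(t)\ge\frac t{1-t}h(1/2)$. Thus $h(1/2)\le8\eps/t\le16L\sqrt\eps$.
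\hfill$\Box$

\medskip
The squares of the entries of $\psi$ form a probability distribution on triples of vertices. We can now show that two vertices of a random triple are usually adjacent.

\begin{lemma}\label{edge}
$\displaystyle\sum_a\sum_{u,w:\,uw\notin E}\psi(u,w,a)^2\le70\sqrt\eps\log d.$
\end{lemma}

\noindent
{\bf Proof.}\, Consider the Euclidean space of families $X=(X_b)$ of $n\times n$ matrices indexed by the vertices $b$. In this space $Y=(Y_b)$ is a unit vector. Define
$$(\cT X)_b=\sum_aV_aX_bV_a,\qquad(\cS X)_b=PX_bP^{-1}.$$
The operator $\cS$ is symmetric, and its eigenvalues are ratios of eigenvalues of $P$. By (\ref{assume}) they lie in $[d^{-2},d^2]$. For any two families $X,X'$, the Cauchy--Schwarz inequality and (\ref{kraus}) give
$$\langle X',\cT X\rangle=\sum_{a,b}\langle X'_bV_a^T,V_aX_b\rangle\le\|X'\|\,\|X\|,$$
so $\|\cT\|_{\op}\le1$. By (\ref{sym}) we have $P^{-1}V_aP=V_a^T$. Thus $\cS^{-1}\cT\cS$ is the adjoint of $\cT$, and it also has norm at most $1$.

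Again by (\ref{sym}), $Y_bV_a^T=V_bY_a$. If $\varphi'$ is obtained from $\varphi$ by exchanging the second and fourth coordinates, then Lemma \ref{four} shows that
$$\langle Y,\cT Y\rangle=\sum_{a,b}\langle V_bY_a,V_aY_b\rangle=\langle\varphi',\varphi\rangle\ge1-2\eps.$$
So Lemma \ref{harnack} applies with $L=2\log d$.

To interpret its conclusion, put $W=B^{1/4}M^{-1/4}$ and note that $0\preceq W\preceq I$. We have $P^{-1/2}V_aP^{1/2}=WD_aW$, and therefore, by (\ref{kraus}),
$$(\cS^{-1/2}\cT\cS^{1/2}X)_b=W\big(B\circ(WX_bW)\big)W.$$
Writing $Z_b=WY_bW$, we obtain
\begin{equation}\label{weighted}
\sum_b\sum_{u,w}B_{uw}Z_b(u,w)^2\ge1-32\sqrt\eps\log d.
\end{equation}

The terms with $u=w$ contribute little to this sum. Indeed, fix $u$ and let $g(x)=(WR)_{ux}^2$. Then $g\ge0$ and $\sum_xg(x)=(WBW)_{uu}\le B_{uu}=\lambda$. Also $Z_b(u,u)=N^{-1/2}\sum_xg(x)R_{bx}$. Since no entry of $B$ exceeds $\lambda$,
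$$\sum_bZ_b(u,u)^2=g^TBg/N\le\lambda^3/N.$$
So the terms with $u=w$ in (\ref{weighted}) add up to at most $n\lambda^4/N\le\eps$. The remaining nonzero terms are those with $uw\in E$. As $\|Z\|\le\|Y\|=1$, it follows that
\begin{equation}\label{nonedge}
\sum_b\sum_{u,w:\,uw\notin E}Z_b(u,w)^2\le32\sqrt\eps\log d+\eps.
\end{equation}

It remains to compare $Z$ with $Y$. We have $0\preceq I-W\preceq I-W^4=(\lambda^2-\lambda)M^{-1}$, and all these matrices commute with $B$. Hence, by (\ref{sym}),
$$\sum_b\|(I-W)Y_b\|^2=\frac{\tr\big((I-W)^2BM\big)}N\le\frac{n\lambda^4}N\le\eps.$$
Since $Y_b$ is symmetric and $Y_b-Z_b=(I-W)Y_b+WY_b(I-W)$, this gives $\|Y-Z\|\le2\sqrt\eps$. Together with (\ref{nonedge}), it bounds the sum in the lemma by $2(32\sqrt\eps\log d+\eps)+8\eps\le70\sqrt\eps\log d$.
\hfill$\Box$

\medskip
We now apply $V$ repeatedly to get many vertices instead of three. This requires some standard facts about marginals. Let $\Phi$ be a unit tensor whose coordinates range over the vertices of $G$, and let $J$ be a list of some of its coordinates. Regard $\Phi$ as a matrix whose rows are indexed by the values of the coordinates in $J$, and whose columns are indexed by the values of the others. The \emph{marginal} of $\Phi$ on $J$ is the matrix $\Phi_J=\Phi\Phi^T$. It is positive semidefinite with trace $1$. Its diagonal is the distribution of the coordinates in $J$ when an index is chosen with probability equal to the square of its entry. We use the following properties.

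\begin{itemize}
\item[(a)] Applying $V$ to a coordinate outside $J$ does not change $\Phi_J$, because $V$ is an isometry.
\item[(b)] Suppose that we apply $V$ to a coordinate in $J$ and keep only one of the two new coordinates in $J$. Then the marginal changes by applying the map $\cC(X)=\sum_aV_aXV_a^T$ to this coordinate. It does not matter which of the two is kept, since the range of $V$ is symmetric.
\item[(c)] The maps $\cC\otimes\mathrm{id}$ and $\mathrm{id}\otimes\cC$ preserve positive semidefiniteness and, by (\ref{kraus}), the trace. Splitting a symmetric matrix into its positive and negative parts shows that they do not increase its trace norm.
\item[(d)] For unit tensors $\Phi,\Phi'$ we have $\|\Phi_J-\Phi'_J\|_1\le2\|\Phi-\Phi'\|$. This follows from the inequality $\|XX'\|_1\le\|X\|\,\|X'\|$ for matrices.
\end{itemize}

\begin{lemma}\label{tree}
Let $t\ge1$ be an integer, $m=2^t$ and $s=d/(400\lambda)$. There are jointly distributed random vertices $x_1,\dots,x_m$ of $G$ with the following properties.
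\begin{itemize}
\item[(i)] For all $i\ne j$, we have $\Pr[x_ix_j\notin E]\le70\sqrt\eps\log d+8t\sqrt\eps$.
\item[(ii)] If $S$ is a set of at most $s$ vertices which is determined by $(x_j)_{j\ne i}$, then $\Pr[x_i\in S]\le1/4$.
\end{itemize}
\end{lemma}

\noindent
{\bf Proof.}\, Regard $\psi_0=N^{-1/2}P$ as a unit tensor with two coordinates. Both of its marginals on one coordinate are equal to $\rho=BM/N$, and $\psi=(V\otimes I)\psi_0$. Since $\psi$ is symmetric, all its marginals on one coordinate equal $\rho$, and all its marginals on two coordinates equal $\sigma=V\rho V^T$. In particular $\cC(\rho)=\rho$.

The marginal of $\varphi$ on the coordinates $(1,3)$ is $(\cC\otimes\mathrm{id})\sigma$, and its marginal on $(4,3)$ is $\sigma$. Exchange the coordinates $1$ and $4$, and use Lemma \ref{four} and (d). We get
\begin{equation}\label{stable}
\|(\cC\otimes\mathrm{id})\sigma-\sigma\|_1\le4\sqrt\eps.
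\end{equation}
By symmetry the same bound holds for $\mathrm{id}\otimes\cC$.

Start with $\psi_0$ and apply $V$ to its first coordinate. Then apply $V$ to both new coordinates, and continue in this way for $t$ rounds in total. The result is a unit tensor $\Phi$ with $m+1$ coordinates. One of them is the second coordinate of $\psi_0$, and the other $m$ are the leaves of a binary tree of depth $t$. Choose an index of $\Phi$ with probability equal to the square of its entry, and let $x_1,\dots,x_m$ be its values at the leaves.

Since $\cC(\rho)=\rho$, every node of the tree has marginal $\rho$ when it is created. So the two children of any node have joint marginal $\sigma$. If the nearest common ancestor of two leaves is $k$ levels above them, then their joint marginal is $(\cC^{k-1}\otimes\cC^{k-1})\sigma$. By (c) and (\ref{stable}), this differs from $\sigma$ by at most $8t\sqrt\eps$ in trace norm. The absolute values of the diagonal entries of a matrix add up to at most its trace norm, so (i) follows from Lemma \ref{edge}.

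For (ii), let $\mu=d/(20\lambda)$, and let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $B$ with eigenvalue at least $\mu$. Since $\tr B=n\lambda$,
$$\tr\big((I-\Pi)\rho\big)\le\frac{(\mu+\lambda^2)n\lambda}N\le\frac1{20}+\eps.$$
Moreover $\Pi\preceq B/\mu$. Hence, if $|S|\le s$, the principal submatrix of $\Pi$ on $S$ has operator norm at most $(s+\lambda)/\mu$. For every $f\in\mathbb R^n$, the restriction $f|_S$ therefore satisfies
$$\|f|_S\|^2\le2\|(\Pi f)|_S\|^2+2\|(I-\Pi)f\|^2\le\frac{2(s+\lambda)}\mu\|f\|^2+2\|(I-\Pi)f\|^2.$$
Fixing all the coordinates of $\Phi$ except the $i$-th leaf determines both a vector $f\in\mathbb R^n$ and the set $S$. The matrices $ff^T$, over all such choices, add up to $\rho$. Summing the last inequality over these choices gives
$$\Pr[x_i\in S]\le\frac{2(s+\lambda)}\mu+\frac1{10}+2\eps\le\frac15+42\eps\le\frac14.\eqno\Box$$

\medskip
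We are now ready to prove the main result.

\medskip
\noindent
{\bf Proof of Theorem \ref{main}.}\, We first arrange that (\ref{assume}) holds. Replacing $\lambda$ by $\lambda+1\le2\lambda$ only affects the constant $C$. So we may assume that $\lambda\ge2$ and that the eigenvalues of $B=A+\lambda I$ are at least $1$. If $\lambda^4/d>10^{-4}$, then for large $C$ the required density is negative, and the whole vertex set will do. Hence we may assume that $\lambda^4/d\le10^{-4}$.

Next, pass to an induced subgraph of largest average degree. This does not decrease the smallest eigenvalue, and a larger $d$ only strengthens the conclusion. Thus we may assume that every subgraph of $G$ has average degree at most $d$. If $U$ is the neighborhood of a vertex $x$, then
$$|U|^2=\Big\langle z_x,\sum_{u\in U}z_u\Big\rangle^2\le\lambda\big(2e(U)+\lambda|U|\big)\le\lambda(d+\lambda)|U|.$$
So the maximum degree is at most $\lambda(d+\lambda)$, and the eigenvalues of $B$ and $M$ are at most $\lambda(d+\lambda)+\lambda^2\le d^2$. This gives (\ref{assume}).

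Apply Lemma \ref{tree} with $t=\lceil\log_2d\rceil\le2\log d$. Note that $m\ge s\ge200$. Each pair $x_i,x_j$ with $i\ne j$ is nonadjacent with probability at most $\eta=86\sqrt\eps\log d$. Call an index $i$ \emph{heavy} if $x_j=x_i$ for at least $m/s$ indices $j\ne i$, and \emph{light} otherwise. At most $s$ vertices occur $m/s$ or more times among $(x_j)_{j\ne i}$. So by (ii), each index is heavy with probability at most $1/4$. By Markov's inequality, there is an outcome with at least $m/2$ light indices and at most $3\eta m^2$ ordered pairs $i\ne j$ such that $x_ix_j\notin E$. Fix this outcome.

Let $w_u$ be the number of light indices $i$ with $x_i=u$. Then $w_u\le m/s+1\le2m/s$ and $\sum_uw_u\ge m/2$. Form a set $S$ by including each vertex $u$ independently with probability $sw_u/(2m)$. The expected size of $S$ is at least $s/4\ge50$, so by Chebyshev's inequality $|S|\ge s/8$ with probability more than $1/2$. The expected number of ordered pairs of distinct nonadjacent vertices in $S$ is at most $3\eta s^2/4$, so with probability at least $3/4$ there are at most $3\eta s^2$ such pairs. When both events occur, $|S|\ge d/(3200\lambda)$ and the density of $S$ is at least
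$$1-192\eta-\frac1{|S|}\ge1-O(\sqrt\eps\log d).$$
Since $\sqrt\eps=\lambda^2/\sqrt d$, this completes the proof.
\hfill$\Box$

\subsection{Forbidding a clique}

In this subsection we prove Theorem \ref{cut}. Following earlier work on the surplus (see \cite{GJS,JMTZ} and their references), we use the semidefinite relaxation of Max Cut. Charikar and Wirth \cite{CW} proved that there is an absolute constant $C_0$ such that every symmetric $n\times n$ matrix $Q$ with zero diagonal, $n\ge2$, satisfies
$$\max\big\{\langle Q,X\rangle:\ X\succeq0,\ X_{uu}=1\text{ for all }u\big\}\le C_0\log n\max_{x\in\{-1,1\}^n}x^TQx.$$
By semidefinite programming duality, the left side is the minimum of $\sum_uy_u$ over all vectors $y$ with $\operatorname{diag}(y)-Q\succeq0$. For $Q=-A$, the maximum on the right side is four times the surplus. This gives the following.

\begin{lemma}\label{dual}
If a graph on $n\ge2$ vertices has surplus $q$, then there are numbers $y_u\ge0$ such that $A+\operatorname{diag}(y)\succeq0$ and $\sum_uy_u\le4C_0\,q\log n$.
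\end{lemma}

\noindent
{\bf Proof of Theorem \ref{cut}.}\, Let $q$ be the surplus of $G$. A graph with an edge has surplus at least $1/2$, so by choosing $c$ small we may assume that $e$ is large. We may also assume that $q\le e^{5/8}$, and that $G$ has no isolated vertices, so that $n\le2e$. Take $y$ from Lemma \ref{dual} and put $\tau=\sum_uy_u=O(q\log e)$. In particular $\tau\le e/(4\log^2e)$.

Let $U_0=\{u:y_u<1\}$ and $U_i=\{u:2^{i-1}\le y_u<2^i\}$ for $i\ge1$. At most $2\log e$ of these sets are nonempty. Choose vectors $z_u$ with Gram matrix $A+\operatorname{diag}(y)$. By the triangle inequality,
$$\sqrt{2e}\le\Big\|\sum_uz_u\Big\|\le\sum_{i:\,U_i\ne\emptyset}\Big\|\sum_{u\in U_i}z_u\Big\|\le\sum_{i:\,U_i\ne\emptyset}\sqrt{2e(U_i)+\tau}.$$
Hence some $U_i$ spans $e'\ge e/(8\log^2e)$ edges. Every edge $uw$ satisfies $y_uy_w\ge1$, so $i\ne0$.

The eigenvalues of $G[U_i]$ are at least $-\lambda$, where $\lambda=2^i$. We have $\sqrt{e'}\le|U_i|\le2\tau/\lambda$. Therefore $\lambda\le2\tau/\sqrt{e'}$, and the average degree $d$ of $G[U_i]$ satisfies $2\le e'\lambda/\tau\le d\le2e$. It follows that
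$$\frac{\lambda^2}{\sqrt d}\le\lambda^{3/2}\sqrt{\frac\tau{e'}}\le\frac{3\tau^2}{(e')^{5/4}}=O\Big(\frac{q^2\log^{9/2}e}{e^{5/4}}\Big).$$
By Theorem \ref{main}, $G$ contains a nonempty set of density at least $1-O(q^2e^{-5/4}\log^{11/2}e)$. By Tur\'an's theorem, every set in a $K_r$-free graph has density at most $1-1/(r-1)$. Comparing the two bounds gives $q=\Omega\big(e^{5/8}r^{-1/2}\log^{-11/4}e\big)$, which is more than we need.
\hfill$\Box$

\subsection{Cosine sums}

Here we apply Theorem \ref{main} to a Cayley graph of the integers. As in \cite{JMTZ,Be}, the final contradiction comes from translating a structured set along an arithmetic progression.

\medskip
\noindent
{\bf Proof of Corollary \ref{chowla}.}\, Let $f(x)=\sum_{a\in\Gamma}\cos ax$ and $\lambda=-2\min f$. The means of $f$ and $f^2$ over a period are $0$ and $n/2$, and $(f+\lambda/2)(n-f)\ge0$. Hence $\lambda\ge1$. Suppose for a contradiction that $\lambda\le2c\,n^{1/4}/\sqrt{\log n}$. In this proof $o(1)$ denotes a quantity which tends to $0$ as $c\to0$, uniformly in $\Gamma$.

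Join two integers $u,w$ if $|u-w|\in\Gamma$, and let $A$ be the adjacency matrix of this infinite graph. For every finitely supported real function $g$,
$$\sum_{u,w}(A+\lambda I)_{uw}\,g(u)g(w)=\frac1{2\pi}\int_0^{2\pi}\Big|\sum_ug(u)\exp(iux)\Big|^2\big(\lambda+2f(x)\big)\,dx\ge0.$$
So there are vectors $z_u$, $u\in\mathbb Z$, in a real inner product space with Gram matrix $A+\lambda I$. A long interval induces a graph with average degree between $n$ and $2n$ and with all eigenvalues at least $-\lambda$. By Theorem \ref{main} there is a finite set $X$ of size $s\ge n/(C\lambda)$ with density at least $1-\eta$, where $0<\eta=o(1)$. Both $\lambda^2/s$ and $\lambda n/s^2$ are $O(\lambda^3/n)=o(1)$.

For a nonempty finite set $U$, let $z_U$ be the average of $z_u$ over $u\in U$, and let $Q_U$ be the average of $z_u\otimes z_u$. Then
$$\|z_U\|^2\le1+\lambda/|U|,\qquad\|Q_U\|^2\le1+\lambda^2/|U|.$$
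If $U$ is a translate of $X$, then $\|z_U\|^2\ge1-\eta$. By convexity, the average of $\langle z_u,z_U\rangle^2$ over $u\in U$ is at least $\|z_U\|^4$. Hence
$$\|Q_U-z_U\otimes z_U\|^2\le\|Q_U\|^2-\|z_U\|^4=o(1).$$
Every entry of $A+\lambda I$ is at most its own square. So any two translates $U,U'$ of $X$ satisfy
$$\langle z_U,z_{U'}\rangle\le\langle Q_U,Q_{U'}\rangle=\langle z_U,z_{U'}\rangle^2+o(1).$$
When $c$ is small, this implies that
\begin{equation}\label{gap}
\langle z_U,z_{U'}\rangle\notin[1/3,2/3].
\end{equation}

Let $X_0$ be the set of vertices of $X$ with at least $(1-\sqrt\eta)s$ neighbors in $X$. Then $|X\setminus X_0|\le\sqrt\eta\,s$, so $X_0$ contains at least $s^2/2$ ordered adjacent pairs. Their differences take at most $2n$ values. Hence there is $t\ne0$ such that $U=X_0\cap(X_0+t)$ has at least $s^2/(4n)$ elements. For this set $\|z_U\|^2\le1+o(1)$, while both $\langle z_U,z_X\rangle$ and $\langle z_U,z_{X+t}\rangle$ are at least $1-\sqrt\eta$. Thus $z_X$ and $z_{X+t}$ are both within $o(1)$ of $z_U$. By translation invariance,
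$$\|z_{X+jt}-z_{X+(j+1)t}\|=\|z_X-z_{X+t}\|=o(1)\quad\text{for all }j.$$
The sequence $\langle z_X,z_{X+jt}\rangle$, $j=0,1,\dots$, therefore starts at $1+o(1)$ and changes by $o(1)$ at each step. It equals $0$ for large $j$, so one of its terms lies in $[1/3,2/3]$. This contradicts (\ref{gap}).
\hfill$\Box$

\section{Concluding remarks}

The exponent $1/4$ in Theorem \ref{main} cannot be increased. The example is a variant of de Caen's construction of equiangular lines \cite{dC}, which is also the obstruction in \cite{JMTZ}. When $k$ is a power of $4$, there are $k/2$ orthonormal bases of $\mathbb R^k$ such that $|\langle x,y\rangle|=k^{-1/2}$ for any two vectors from different bases \cite{CS}. Take these $n=k^2/2$ vectors as vertices, and join two of them if they lie in the same basis or have positive inner product. With $\lambda=1+\sqrt k/2$ we have
$$2(A+\lambda I)_{xy}=1+\sqrt k\,\langle x,y\rangle+\mathbf 1[x,y\text{ lie in the same basis}].$$
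All three terms are positive semidefinite. So the eigenvalues of $A$ are at least $-\lambda$, and $d+\lambda\ge n/2$. In particular $\lambda=\Theta(d^{1/4})$.

Suppose that a set $S$ of size $s\ge5k$ has density at least $0.9$. Summing the above identity over $S\times S$ gives $\sqrt k\,\|\sum_{x\in S}x\|^2\ge0.6s^2$. By convexity, the unit vector $v$ in the direction of this sum satisfies $\sum_{x\in S}\langle x,v\rangle^4\ge0.36s/k\ge1.8$. On the other hand, the matrices $xx^T-I/k$ coming from different bases are orthogonal. Projecting $vv^T$ onto the spans of these $k/2$ families gives $\sum_x(\langle x,v\rangle^2-1/k)^2\le1$, where the sum is over all vertices. Thus $\sum_x\langle x,v\rangle^4\le3/2$, a contradiction. So every set of density at least $0.9$ has $O(d^{1/2})$ vertices, although $d/\lambda$ has order $d^{3/4}$.

The same graphs have surplus at most $\lambda n/4=O(e^{5/8})$. The proof of Theorem \ref{cut} shows that every graph with surplus at most $e^{5/8-\delta}$ contains a set of at least $e^{3/8}$ vertices with density $1-o(1)$, and the example shows that the exponent $5/8$ is optimal for this statement. These graphs contain large cliques, however, so they do not show that Theorem \ref{cut} is tight. Determining the best exponent valid for all $K_r$-free graphs remains an interesting problem, as does closing the gap between $1/4$ and $1/2$ in Chowla's problem. It would also be good to know whether the logarithm in Theorem \ref{main} can be removed.

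\end{document}
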